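\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[4]

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tD}{\tilde{\Delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf A reflection positive conformal planar QFT\\[0.5ex]
in four dimensions}

\vskip 1cm

\textbf{Abstract} \vskip 3mm
\begin{minipage}{13cm}
At infinite noncommutativity, the graphs of a scalar field on Moyal
space reduce to the planar ones. We construct an interacting theory of
this kind in four dimensions and prove Osterwalder-Schrader reflection
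positivity for all its Schwinger functions. The field has a cubic
interaction and a long-range propagator of scaling dimension
$(4+\eps)/3$. For small $\eps>0$ the planar skeleton expansion
converges, and the Migdal-Polyakov equation for the vertex has a real
solution. The Schwinger functions are cyclically symmetric, conformally
covariant and clustering. They continue to two positive-energy fields
on Minkowski space with non-zero three-point function. Neither field is
local by itself, but they commute with each other at spacelike
distance. Positivity comes from a sum-of-squares formula in which every
planar diagram is cut along a random spanning tree.
\end{minipage}
\end{center}

\noindent
{\bf MSC2020:} 81T08, 81T18, 81T40, 81T75
\\[1ex]
{\bf Keywords:} quantum field theory in 4 dimensions, planar limit,
reflection positivity, conformal invariance, skeleton expansion

\section{Summary of previous work}

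Grosse and Wulkenhaar \cite{GW13} studied the self-dual $\phi^4$-model
on four-dimensional Moyal space in the limit $\theta\to\infty$ of
infinite noncommutativity. This model has vanishing $\beta$-function
\cite{DGMR}, and its limit is exactly solvable \cite{GW12,GHW}. They
found Euclidean invariant Schwinger functions and asked whether these
are reflection positive. The aim is an interacting four-dimensional
theory with a Hilbert space and positive energy, which the ordinary
$\phi^4_4$-model does not provide \cite{ADC}. For the two-point
function there is numerical evidence of positivity at negative coupling
\cite{GW14}, and a proof in the cubic variant of the model \cite{GSW}.
Two shortcomings were already identified in \cite{GW13}: the
interaction transfers no momentum, and the Schwinger functions do not
cluster.

There is another limit $\theta\to\infty$, in which momentum is
transferred. If one omits the oscillator potential of the self-dual
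model, the Moyal phases suppress every ribbon graph except the planar
ones with one boundary component. These keep their commutative
amplitudes, up to a phase in the external momenta \cite{Filk,MRS}. The
same graphs describe $\frac1N\langle\mathrm{tr}\,
\phi(x_1)\cdots\phi(x_n)\rangle$ for an $N{\times}N$-matrix field at
$N=\infty$. Since their number grows only exponentially, they can be
summed. In this way 't~Hooft \cite{tH} and Rivasseau \cite{Riv}
constructed the planar $\phi^4_4$-model at negative coupling. Closest
to the present work is Felder's construction \cite{Fel} of an
ultraviolet fixed point for planar $\phi^4_4$-theory with a long-range
propagator. Reflection positivity is not among the results of these
papers. The usual proof needs a measure, and the actions in question
are unbounded below.

A fixed point can also be approached directly. Polyakov \cite{Pol} and
Migdal \cite{Mig} proposed to insert conformal propagators and vertices
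into the skeleton expansion and to demand that the vertex reproduces
itself. Mack and Todorov \cite{MT} showed that the individual graphs
are finite, and Mack and Symanzik \cite{MS} derived unitarity relations
within the expansion. Convergence of the sum is still posed as a
question in \cite{LR}. For long-range models, conformal invariance of
a fixed point was shown to all orders in \cite{PRRZ}, and a real
conformal spectrum was found for a cubic model in a melonic limit in
\cite{BD}.

In this paper we carry out the Migdal-Polyakov programme for a planar
long-range cubic field on $\R^4$. We prove convergence, clustering and,
as the main point, reflection positivity of the whole hierarchy of
Schwinger functions.

\section{Schwinger functions}

A \emph{diagram} with $n$ legs is a finite graph drawn in a disc, up to
orientation-preserving homeomorphism, with $n$ univalent boundary
points numbered in cyclic order. Its inner nodes have valence three
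(\emph{vertices}) or two (\emph{bonds}), and its edges are called
\emph{lines}. A \emph{$k$-part} is a non-empty connected set of inner
nodes, with all lines between them, from which exactly $k$ further
lines (its legs) emanate. A part is \emph{proper} if removal of one of
its lines never disconnects it. Diagrams with $0$-parts or $1$-parts
are excluded throughout. Equivalently, every component reaches the
boundary and every line separates two different faces.

A \emph{correction} is a $2$-part, or a $3$-part with more than one
node. A \emph{skeleton} is a diagram without corrections. A diagram
with three legs is \emph{primitive} if its only correction is the set
of all its inner nodes. Skeletons and primitive diagrams have no bonds.

Let $G(u,v)$, $\Gamma(u,v,w)$ and $B(u,v)$ be symmetric kernels on
$\R^4$. Give the boundary points of a diagram $D$ the positions
$x_1,\dots,x_n$, and give every inner node one integration variable per
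incident line. Thus a vertex occupies a \emph{triangle} in $\R^4$. The
amplitude $A_D[G,\Gamma,B](x_1,\dots,x_n)$ is the integral of the
product of $G$ over the lines, $\Gamma$ over the vertices and $B$ over
the bonds. In the amputated amplitude $A^{\rm amp}_D$ the legs are
omitted and their inner ends are fixed at the $x_i$. For
$0<\eps\le\frac14$ we put
\begin{align}
\Delta&=\frac{4+\eps}{3}\;,\qquad \tD=4-\Delta\;,\qquad
\alpha=4-2\Delta\in\big(1,\tfrac43\big)\;,\nonumber\\
G(x,y)&=|x-y|^{-2\Delta}\;,\qquad
\Gamma(x,y,z)=\eps g\,\big(|x-y|\,|y-z|\,|z-x|\big)^{-\tD}\;.
\label{kernels}
\end{align}

\begin{Definition}
Let $g>0$ solve the Migdal-Polyakov equation
\begin{align}
\Gamma=\sum_{D\ \mathrm{primitive}}A_D^{\rm amp}[G,\Gamma]\;.
\label{MP}
\end{align}
The planar Schwinger functions are $S_0=1$ and
\begin{align}
S_n=\sum_{D\ \mathrm{skeleton\ with}\ n\ \mathrm{legs}}A_D[G,\Gamma]\;.
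\label{Sn}
\end{align}
The sum over the connected skeletons is denoted by $S^c_n$.
\end{Definition}
We add three remarks.
\begin{itemize}\itemsep 0pt
\item These are the planar Dyson equations for the formal action
$\int\big(\frac12\phi(-\partial^2)^{\alpha/2}\phi
-\frac{g_0}{3}\phi\star\phi\star\phi\big)$, with mass and tadpole tuned
to zero. The interaction is slightly non-renormalisable. The absence of
a bare vertex in (\ref{MP}) is the condition for an ultraviolet fixed
point. The action plays no role in the proofs.
\item $G$ and $\Gamma$ are the full propagator and the full proper
vertex. In particular $S_1=0$ and $S_2=G$.
\item $S_n$ is the sum, over non-crossing partitions of its arguments,
of products of connected functions.
\end{itemize}
We write $\vartheta(x^0,\vec x)=(-x^0,\vec x)$. The letter $K$ stands
for constants which are independent of $\eps$, $g$, $n$ and the
diagram, and which may change from line to line.

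\begin{Theorem}\label{Thm:main}
For all sufficiently small $\eps>0$, equation (\ref{MP}) has exactly
one solution $g>0$, and $g^2\le K\eps$. The series (\ref{Sn}) converges
and has the following properties.
\begin{enumerate}\itemsep 0pt
\item[(i)] Growth: $\int S_n(x)\prod_i(1+|x_i|^2)^{-\tD}dx_i\le K^n$.
\item[(ii)] Covariance: $S_n(\varphi x_1,\dots,\varphi x_n)
\prod_i|\varphi'(x_i)|^{\Delta}=S_n(x_1,\dots,x_n)$ for every
M\"obius transformation $\varphi$.
\item[(iii)] Symmetry: $S_n$ is invariant under cyclic permutation and
reversal of its arguments.
\item[(iv)] Clustering: $S_{m+n}(f\otimes h_a)\to S_m(f)S_n(h)$ for
$|a|\to\infty$, where $f,h$ are continuous with compact support and
$h_a$ is the translate of $h$ by $a\in\R^4$.
\item[(v)] Interaction: $S_n^c>0$ for all $n\ge2$. In particular,
$S_3=\lambda\prod_{i<j}|x_i-x_j|^{-\Delta}$ with $\lambda>0$.
\item[(vi)] Reflection positivity: for every finite sequence of
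continuous functions $f_n$ with compact support in
$\{x_1^0>0,\dots,x_n^0>0\}$,
\begin{align}
\sum_{m,n}\int dx\,dy\;
\overline{f_m(\vartheta x_m,\dots,\vartheta x_1)}\,
f_n(y_1,\dots,y_n)\,S_{m+n}(x,y)\ge0\;.
\label{RP}
\end{align}
\end{enumerate}
\end{Theorem}

\noindent\emph{Proof of all statements except (vi).}
At every integration point the exponents in (\ref{kernels}) add up to
$2\Delta+2\tD=8$. Hence all amplitudes are M\"obius covariant. The
M\"obius group is transitive on triples of distinct points, so a
primitive diagram with $v$ vertices has
$A_D^{\rm amp}=c_D\,g^{v-1}\Gamma$ with $c_D>0$. Equation (\ref{MP})
becomes
\[
F(g):=\sum_Dc_D\,g^{v-1}=1\;.
\]
Corollary~\ref{Cor:bounds}(a) in the Appendix gives
$c_D\le K^v/\eps$. There are at most $K^{n+v}$ diagrams with $n$ legs,
$v$ vertices and no bonds \cite{Tut}. Therefore $F$ is finite and
continuous on an interval $[0,1/K]$. It vanishes at $0$ and is strictly
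increasing wherever it is finite.

For a lower bound take the one-loop diagram, $v=3$, with $x_1,x_2,x_3$
at mutual distance $1$. Restrict each triangle to the ball of radius
$\frac14$ about its fixed corner. The three lines are then bounded
below. Since $8-3\tD=\eps$, each triangle contributes at least
$K^{-1}\eps g\int_0^{1/4}r^{\eps-1}dr\ge g/K$. Thus
$F(g)\ge g^2/(K\eps)$, and for small $\eps$ there is a unique solution,
with $g^2\le K\eps$.

Summation of Corollary~\ref{Cor:bounds}(c) now gives (i), because there
are at most $4^n$ non-crossing partitions. Property (ii) holds term by
term, and the operations in (iii) permute the skeletons. In (iv), the
skeletons in which no component joins the two groups of points add up
to $S_m(f)S_n(h)$. The others contribute $O(|a|^{-2})$ by
Corollary~\ref{Cor:bounds}(d) and the decay of $G$. Finally, all terms
are positive and every trivalent tree is a skeleton, which gives (v).
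\eop

The proof of (vi) occupies the next two sections.

\section{Cutting a planar diagram}

Call a diagram \emph{reduced} if each of its corrections contains a
bond. Let $D$ have $m+n$ legs, and choose two points $a,b$ on the
boundary of the disc which separate the first $m$ legs from the last
$n$. The \emph{network} of $D$ is the graph whose points are the faces
of $D$ and whose edges are the bonds, each joining its two adjacent
faces. A \emph{cut} is a self-avoiding path in the network from the
face of $a$ to the face of $b$. It may have length zero.

A diagram can have many cuts. To count it once we need weights on its
cuts which add up to one and which are positive definite as functions
of the two halves. The path from $a$ to $b$ in a uniform spanning tree,
which is the loop-erased random walk \cite{Pem}, has both properties.

\begin{Proposition}\label{Prop:cut}
Let $G_0,\Gamma_0,B$ be real, symmetric, $\vartheta$-invariant kernels.
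Suppose that $B(\vartheta u,v)$ is a bounded positive semidefinite
kernel and that $\sum_{D\ \mathrm{reduced}}A_D[|G_0|,|\Gamma_0|,|B|]$
is locally integrable for each number of legs. Let $S^{\rm cut}_{m,n}$
be the sum of $A_D[G_0,\Gamma_0,B]$ over the reduced diagrams with
$m+n$ legs which possess a cut. Then (\ref{RP}) holds with
$S^{\rm cut}_{m,n}$ in place of $S_{m+n}$.
\end{Proposition}
\pf A cut $c$ with faces $F_0,\dots,F_k$ defines a simple arc from $a$
to $b$ through $k$ bonds. Remove these bonds and split the disc along
the arc. Each of the two resulting diagrams $D_1,D_2$ is a \emph{half}:
a reduced diagram with $k$ consecutive extra legs such that the $k+1$
faces along these legs are distinct.

Conversely, glue any two halves with the same $k$ by means of $k$
bonds. Every component of a half has an ordinary leg, since otherwise
the faces before its first and after its last extra leg would
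coincide. Every line still separates different faces. So the result is
a diagram with a cut. It is reduced, because a correction either
contains one of the $k$ new bonds or lies in one half. Hence
$(D,c)\leftrightarrow(D_1,D_2)$ is a bijection.

Consider the component of the network which contains $c$, and let
$p(c)$ be the fraction of its spanning trees which contain $c$. Every
spanning tree contains exactly one cut, so $\sum_cp(c)=1$. Let
$\Lambda$ be the Laplace matrix of the component. By Kirchhoff's
theorem, the number of spanning trees is the minor of $\Lambda$ with
$F_0$ deleted. The number of those which contain $c$ is the minor with
$F_0,\dots,F_k$ deleted. Thus $1/p(c)$ is the determinant of a Schur
complement. Its quadratic form is the minimum of
$\sum_{\rm bonds}|z_F-z_{F'}|^2$ for prescribed values
$z_0=0,z_1,\dots,z_k$ on $F_0,\dots,F_k$. Every other face lies in just
one half, so this minimum splits as
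\[
\sum_{i=1}^k|z_i-z_{i-1}|^2+Q_{D_1}(z)+Q_{D_2}(z)\;.
\]
Here $Q_{D_j}\ge0$ is the corresponding minimum for the bonds of $D_j$
alone. Consequently
\begin{align}
p(c)=\int_{\mathbb C^k}d\mu_k(z)\;e^{-Q_{D_1}(z)}\,e^{-Q_{D_2}(z)}\;,
\qquad d\mu_k(z)=\prod_{i=1}^ke^{-|z_i-z_{i-1}|^2}\frac{d^2z_i}{\pi}\;.
\label{pc}
\end{align}
Put $\Psi_k(z,v)=\sum_n\sum_De^{-Q_D(z)}\int dy\,f_n(y)A_D(v,y)$, where
$D$ runs through the halves with $k$ extra legs at $v$ and $n$ ordinary
legs at $y$. Insert $1=\sum_cp(c)$ and (\ref{pc}) into
$S^{\rm cut}_{m,n}$, replace $D_1$ by its mirror image and reflect all
its points. The left hand side of (\ref{RP}) becomes
\[
\sum_{k\ge0}\int d\mu_k(z)\int du\,dv\;\overline{\Psi_k(z,u)}\;
\prod_{i=1}^kB(\vartheta u_i,v_i)\;\Psi_k(z,v)\;\ge\;0\;.
\]
All rearrangements converge absolutely, because the integrand of
(\ref{pc}) is positive and the $p(c)$ add up to one. \eop

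\section{Reflection positivity}

Proposition~\ref{Prop:cut} does not apply to (\ref{Sn}) as it stands,
since a skeleton has no bonds. Cutting its lines instead does not help:
the triangles extend across the plane $x^0=0$, and two skeletons do not
glue to a skeleton. We therefore resolve all vertices and lines into an
infinite random graph. From this graph we read off, for every
$\delta>0$, an exact expansion of $S_n$ into reduced diagrams. For
$\delta\to0$ the diagrams without a cut will lose all their weight.

\subsection{Nested corrections}

Join the legs of a three-leg diagram in an outer vertex. The diagram is
primitive if and only if the resulting graph on the sphere is
trivalent, has at least four vertices, and can be split by cutting at
most three lines only by isolating one vertex. This condition does not
refer to the outer vertex. Hence
\begin{align}
\text{a change of the outer vertex preserves primitivity.}
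\label{reroot}
\end{align}

A \emph{chain} is a line subdivided by a finite, possibly empty,
sequence of proper $2$-parts. A single bond is such a part. By
\emph{insertion} we mean that vertices are replaced by proper $3$-parts
and lines by chains. The inserted parts are called \emph{pieces}. We
need Dyson's decomposition \cite{Dys} in the following form.

\begin{Lemma}\label{Lem:Dyson}
\begin{enumerate}\itemsep 0pt
\item[(a)] Every diagram arises uniquely by insertion into a skeleton.
Every proper correction lies in a piece.
\item[(b)] Every proper $3$-part other than a vertex arises uniquely by
insertion into the vertices and inner lines of a primitive diagram.
Every smaller proper correction lies in a piece.
\item[(c)] Every proper $2$-part other than a bond consists uniquely of
the vertex $L$ at its first leg, two chains, and a proper $3$-part $R$
at its second leg. Among its proper corrections which do not lie in a
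piece there is a smallest one, $L'$. If $R$ is a vertex, $L'$ is the
whole part. Otherwise decompose $R$ by (b); then $L'$ is what remains
of the whole after deleting the piece at the second leg and its two
chains. The only proper $2$-part not in a piece is the whole.
\end{enumerate}
A correction which is not proper contains a proper $2$-part.
\end{Lemma}
\pf Let two proper parts with at most three legs overlap, that is, meet
without being nested. Then at least two legs of each are lines of the
other. It follows that both are $3$-parts and that their union is a
proper $2$-part. Therefore the maximal proper parts with at most three
legs partition the inner nodes in (a), and so do the maximal ones among
those smaller than the whole in (b). Contracting them gives a skeleton
and a primitive diagram, respectively. In (c), remove $L$. A line which
disconnects the remainder can only separate one of the two lines of
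$L$ from the other two legs. This gives the chains and $R$.

Now let $U$ be a proper correction which lies in no piece. Add to it
the pieces which it overlaps. The result comes from a correction of the
underlying diagram, and it is a $2$-part if anything was added. In (a)
this is impossible, and in (b) it forces $U$ to be the whole. This also
proves uniqueness. In (c), either $U$ is the whole, or $U$ is a
$3$-part which contains $L$, overlaps $R$ and misses the node at the
second leg. In the latter case (\ref{reroot}) shows that $L'$ arises by
insertion into a primitive diagram, with $L$ as a piece. The union
$U\cup L'$ is not the whole and hence not a $2$-part. So $U$ and $L'$
are nested, and (b) gives $U\supset L'$.

For the last statement, the maximal proper parts of a non-proper
correction form a tree with at least two leaves. Each leaf carries one
of the at most three legs, so one leaf carries exactly one. \eop

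\subsection{Vertices and self-energies}

Divide (\ref{MP}) by $\Gamma(x,y,z)$. The integrands on the right then
define a probability law for a primitive diagram together with the
positions of its points. To \emph{expand} a triangle means to replace
it by a sample from this law. We expand all new triangles
independently, and so on for infinitely many generations. Lines are
left as they are. We call the result a \emph{vertex tree}. We write
$|e|$ for the length of a line or of a side of a triangle.

\begin{Lemma}\label{Lem:tree}
For a vertex tree on three distinct points, the sum of $|e|+|e|^2$ over
the lines and sides of all generations has finite expectation.
\end{Lemma}
\pf For given $e$, keep only the expansions of the ancestors of $e$.
All other expansions integrate to one. This leaves a finite diagram. By
Lemma~\ref{Lem:Dyson}(b) it has no $2$-part, each of its corrections
contains $e$, and each such pair $(D,e)$ occurs at most once.
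Corollary~\ref{Cor:bounds}(b) bounds the expectation by
$C\sum_vv(Kg)^v$. \eop

Self-energies have overlapping corrections and hence no skeleton
expansion. We replace the usual differentiation trick (cf.\
\cite{MT,MS}) by a shift-invariant measure. A \emph{pointed ladder}
from $x$ to $y$ consists of two triangles, two lines between them, and
independent vertex trees $L$ and $R$ on the two triangles. The points
are distributed according to the $\sigma$-finite measure
\[
\Gamma(x,u_1,u_2)\,G(u_1,v_1)\,G(u_2,v_2)\,\Gamma(v_1,v_2,y)\;du\,dv\;.
\]
Let $\nu_{xy}$ be the resulting measure on pointed ladders.

In the first generation of $R$, let $R'$ be the subtree on the triangle
at $y$. Remove $R'$ and its two lines. By (\ref{reroot}), the rest of
the ladder is a vertex tree $L'$ which has $L$ as its first-generation
subtree at $x$. Define $T(L,R)=(L',R')$. The same operation at the
other end inverts $T$. Moreover $T$ preserves $\nu_{xy}$: after
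expansion of $R$, respectively $L'$, both densities are the product of
$G$ and $\Gamma$ over the same finite diagram.

The set of all lines of a ladder is $T$-invariant. Along an orbit, the
line sets of the left trees increase, have empty intersection and
exhaust all lines. By Lemma~\ref{Lem:tree}, the right triangle of
$T^k(L,R)$ shrinks to $y$ for $k\to\infty$, whereas two of its corners
tend to $x$ for $k\to-\infty$. Almost every orbit thus has a last
element whose right triangle has diameter at least $\frac12|x-y|$.
These elements form a fundamental domain. We call an orbit a
\emph{ladder}. The restriction of $\nu_{xy}$ to a fundamental domain
defines a measure $\Sigma_{xy}$ on ladders which does not depend on the
domain. It is therefore covariant under Euclidean motions, dilations,
exchange of $x$ and $y$, and mirror reflection of the diagrams.

The kernel $G=|x-y|^{\alpha-4}$ is the Green function of the isotropic
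$\alpha$-stable process, with a suitable unit of time. Let
$J(x,y)=j_\alpha|x-y|^{-4-\alpha}$ be the jump density of this process.
The constant $j_\alpha$ is bounded above and below uniformly in $\eps$.
Counting dimensions, we find constants $\sigma,\sigma_s\in(0,\infty]$
with
\begin{align}
\int d\Sigma_{xy}=\sigma J(x,y)\;,\qquad
\int d\Sigma_{xy}\sum_{\text{lines }e}|e|^s
=\sigma_s\,J(x,y)\,|x-y|^s\;.
\label{sigma}
\end{align}

\begin{Lemma}\label{Lem:ladder}
$\sigma,\sigma_1,\sigma_2\le Kg^2$.
\end{Lemma}
\pf Every line belongs to $L'\setminus L$ for exactly one element of
the orbit. Hence the second integral in (\ref{sigma}) equals
$\int d\nu_{xy}\sum_{e\in L'\setminus L}|e|^s$. Keep only the
expansions of the ancestors of $e$ in $R$. By
Lemma~\ref{Lem:Dyson}(b),(c), the resulting diagram has no $2$-part
except the whole, all its corrections contain $e$, and each pair
$(D,e)$ occurs at most once. It has $v\ge2$ vertices, so
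Corollary~\ref{Cor:bounds}(b) at $|x-y|=1$ gives
$\sigma_1,\sigma_2\le Kg^2$.

After $k$ generations, $x$ and $y$ are connected by lines and by
triangles of generation $k$. The total perimeter of the latter tends to
zero by Lemma~\ref{Lem:tree}. Thus $|x-y|\le\sum_{\rm lines}|e|$, and
$\sigma\le\sigma_1$. \eop

\subsection{The expansion into reduced diagrams}

As in Symanzik's random walk representation, we view a line as a path.
Let $\mathbb G_{xy}=\int_0^\infty dt\,p_t(x,y)\,\mathbb P^t_{xy}$,
where $p_t$ is the transition density of the stable process and
$\mathbb P^t_{xy}$ the law of its bridge. This measure has mass
$G(x,y)$ and is compatible with time reversal. The compensation formula
for the Poisson process of jumps \cite{Ber} reads
\begin{align}
\int\mathbb G_{xy}(d\xi)\sum_{\text{jumps of }\xi}h(\xi_1,\xi_2)
=\int du\,dv\,J(u,v)\int\mathbb G_{xu}(d\xi_1)\,
\mathbb G_{vy}(d\xi_2)\,h(\xi_1,\xi_2)
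\label{Mecke}
\end{align}
for $h\ge0$, where $\xi_1,\xi_2$ are the paths before and after the
jump.

Take $\eps$ so small that $\sigma<1$. The \emph{web} of a line with
ends $x,y$ is the following random object. Choose a path with law
$\mathbb G_{xy}/G(x,y)$. Declare each of its jumps $u\to v$,
independently, to be \emph{elementary} with probability $1-\sigma$.
Attach to each other jump a ladder with law
$\Sigma_{uv}/(\sigma J(u,v))$. Repeat this independently for all lines
of these ladders, and so on. The web of a vertex tree or a ladder is
obtained by giving independent webs to its lines. For the web of
$S_n(x_1,\dots,x_n)$ we choose a skeleton and its points with density
proportional to the integrand of (\ref{Sn}), put vertex trees on its
triangles and give webs to all lines.

Fix $\delta>0$. A \emph{mark} is an elementary jump between the
half-spaces $\{x^0>\delta\}$ and $\{x^0<-\delta\}$. Marks occur with
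jump density
\[
B_\delta(u,v)=(1-\sigma)J(u,v)\big(1_{u^0>\delta}1_{v^0<-\delta}
+1_{u^0<-\delta}1_{v^0>\delta}\big)\;.
\]
The power $|u-v|^{-4-\alpha}$ is a positive superposition of free
massive propagators. Hence $B_\delta(\vartheta u,v)$ is a bounded
positive semidefinite kernel.

A web has almost surely finitely many marks. To see this we use
Riesz's composition formula
\begin{align}
\int du\,dv\;|x-u|^{a-4}|u-v|^{b-4}|v-y|^{c-4}
=C_{abc}\,|x-y|^{a+b+c-4}\;,
\label{Riesz}
\end{align}
valid for $a,b,c>0$ and $a+b+c<4$, with $C_{abc}$ continuous. For
$(a,b,c)=(\alpha,2-\alpha,\alpha)$ it shows, together with
(\ref{Mecke}), that the squared jumps of a path from $x$ to $y$ have
expected sum at most $K|x-y|^2$. By (\ref{sigma}), the squared lines of
its ladders have expected sum at most $K\sigma_2|x-y|^2$. For small
$\eps$ we have $K\sigma_2<1$, and the sum over all levels converges
geometrically. With Lemma~\ref{Lem:tree} we conclude that the squared
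jumps of any web have a finite sum. Each mark contributes at least
$4\delta^2$ to it.

Call an object \emph{marked} if its web contains a mark. Let $G_\delta$
and $\Gamma_\delta$ be $G$ and $\Gamma$ multiplied by the probability
that the line, respectively the vertex tree, is unmarked. These kernels
are symmetric and $\vartheta$-invariant. The \emph{core} of a web is
the finite diagram defined by the following recursion.
\begin{itemize}\itemsep 0pt
\item The core of a line is the chain which has, in their order along
the path, a bond for each mark and the core of each marked ladder.
\item The core of an unmarked vertex tree is a vertex. That of a marked
one is its first generation, with the cores of all lines and subtrees
inserted. In the same way we insert cores into the initial skeleton.
\item A marked ladder has a unique pointing for which $L$ is unmarked
and $L'$ is marked. Its core consists of a vertex for $L$, the cores of
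the two lines and the core of $R$.
\end{itemize}

\begin{Proposition}\label{Prop:core}
The core of the web of $S_n$ is a reduced diagram. It equals a given
reduced diagram $D$ with probability
$A_D[G_\delta,\Gamma_\delta,B_\delta]/S_n$.
\end{Proposition}
\pf We use the unnormalised measures, of masses $G$, $\Gamma$ and
$\sigma J$. We claim that the cores of lines, vertex trees and marked
ladders are exactly the reduced chains, proper $3$-parts and proper
$2$-parts other than a bond, and that the mass of the webs with a given
core is its amplitude, amputated in the last two cases. The proof is by
induction along the decomposition of Lemma~\ref{Lem:Dyson}.

For the empty chain and the single vertex this is the definition of
$G_\delta$ and $\Gamma_\delta$. For a chain with $k$ pieces apply
(\ref{Mecke}) $k$ times. The $k+1$ intermediate paths must be unmarked
and give factors $G_\delta$. A jump gives $B_\delta$, or else
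$J\cdot\sigma\cdot\Sigma_{uv}/(\sigma J)=\Sigma_{uv}$, evaluated on the
ladders with the prescribed core. For a marked vertex tree the claim
follows from (\ref{MP}), independence and Lemma~\ref{Lem:Dyson}(b).

For ladders, the set where $L$ is unmarked and $L'$ is marked is a
fundamental domain for the marked ones. We may therefore compute with
$\nu_{uv}$ on this set, and there the four constituents are independent
given their positions. By Lemma~\ref{Lem:Dyson}(c), a $2$-part made of
a vertex $L$, two reduced chains and a reduced $R$ is reduced exactly
when $L'$ contains a bond. This is the condition which defines the
fundamental domain, so the claim holds for ladders.
Lemma~\ref{Lem:Dyson}(a) completes the proof. \eop

\subsection{Existence of cuts}

\begin{Proposition}\label{Prop:exist}
For almost all $x_1,\dots,x_m$ at negative and $y_1,\dots,y_n$ at
positive times, the core of the web of $S_{m+n}(x,y)$ has almost surely
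a cut for all sufficiently small $\delta$.
\end{Proposition}
\pf Consider first a variable plane $\{x^0=t\}$. A line \emph{crosses}
if its ends $x,y$ satisfy $x^0>t>y^0$. The stable process leaves a
half-space by a jump \cite{Ber}. We call the jump by which the path
from $x$ first leaves $\{x^0>t\}$ its \emph{exit jump}. If the exit
jump is elementary, the line has no offspring. Otherwise its
\emph{offspring} are the crossing lines of the ladder on that jump.

By (\ref{Mecke}) the exit jump $u\to v$ has density
$G^t(x,u)J(u,v)G(v,y)/G(x,y)$ on $u^0>t>v^0$. Here $G^t$ is the Green
function of the half-space. Riesz's formula for the ball \cite{BGR}
gives, in the limit of infinite radius,
\[
\frac{G^t(x,u)}{G(x,u)}=\frac{I(r)}{I(\infty)}\;,\qquad
I(r)=\int_0^r\frac{s^{\alpha/2-1}\,ds}{(1+s)^2}\;,\qquad
r=\frac{4(x^0-t)(u^0-t)}{|x-u|^2}\;.
\]
With $\rho=|u-v|/|x-u|$ we have $r\le4\rho(1+\rho)$. Since $\alpha>1$,
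the ratio is at most $K\min(1,\rho^{\alpha/2})\le K\rho^{1/2}$.

Let $N_k(x,y)$ be the expected number of $k$-th generation offspring of
a line, integrated over those $t$ for which it crosses. We claim
$N_k(x,y)\le2^{-k}|x-y|$. This is clear for $k=0$. If it holds for $k$,
then (\ref{sigma}) and (\ref{Riesz}) with
$(a,b,c)=(\alpha-\frac12,\frac32-\alpha,\alpha)$ give
\begin{align*}
N_{k+1}(x,y)&\le\frac{K\,2^{-k}\sigma_1}{G(x,y)}\int du\,dv\;
\frac{G(x,u)}{|x-u|^{1/2}}\,J(u,v)\,|u-v|^{3/2}\,G(v,y)\\
&\le K\sigma_1\,2^{-k}|x-y|\;.
\end{align*}
For small $\eps$, Lemma~\ref{Lem:ladder} closes the induction.

The lines of the initial skeleton and of its vertex trees have finite
total length. Each of the countably many vertex trees in the web has
finite total perimeter. Hence the following holds almost surely for
almost every $t$:
\begin{itemize}\itemsep 0pt
\item the crossing lines among these initial lines, together with their
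offspring of all generations, form a finite set $\mathcal E$;
\item in each vertex tree only finitely many triangles meet the plane,
and no corner lies on it.
\end{itemize}
The second property is not affected by a change of pointing. By
translation invariance and Fubini's theorem, both hold almost surely at
$t=0$ for almost all $(x,y)$. Take $\delta$ so small that the
elementary exit jumps of all lines in $\mathcal E$ are marks.

Call a line \emph{open} if its core contains a route between its ends
which avoids all bonds. Unmarked lines are open. Suppose that a
bond-free route in the core of the web joins some $x_i$ to some $y_j$.
It passes through open initial lines and unmarked triangles. Expand the
latter until no triangle meets the plane. All new lines are unmarked,
so we still have a route of open lines and triangles. One of its lines
must cross, and thus $\mathcal E$ contains an open line.

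The exit jump of an open line in $\mathcal E$ is not a mark, so it
carries a ladder. This ladder is unmarked or has a bond-free route
through its core. The same argument then produces an open crossing line
in the ladder. Every open line in $\mathcal E$ therefore has an open
offspring, which contradicts the finiteness of $\mathcal E$.

So removal of the bonds from the core disconnects the $x_i$ from the
$y_j$. By planarity, $a$ and $b$ then lie in the same face of the
remaining graph. This means that their faces are connected in the
network. \eop

\noindent\emph{Proof of Theorem~\ref{Thm:main}(vi).}
By Proposition~\ref{Prop:core}, the amplitudes of all reduced diagrams
for $(G_\delta,\Gamma_\delta,B_\delta)$ add up to $S_n$, which is
locally integrable. So Proposition~\ref{Prop:cut} applies. Moreover
$S^{\rm cut}_{m,n}$ is $S_{m+n}$ times the probability that the core
has a cut. By Proposition~\ref{Prop:exist} this probability tends to
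one for $\delta\to0$, almost everywhere on the support of the integrand
in (\ref{RP}). Dominated convergence gives the assertion. \eop

\section{Analytic continuation to Minkowski space}

We use the theorem of Osterwalder and Schrader \cite{OS1,OS2} in the
following form. Suppose that Schwinger functions of finitely many
scalar fields are Euclidean invariant, reflection positive, and bounded
on tensor products by $K^n\prod_i\|f_i\|$ for a fixed Schwartz norm.
Then their values at time-ordered points continue to tempered Wightman
distributions which are Poincar\'e invariant, positive and satisfy the
spectrum condition. Clustering gives uniqueness of the vacuum. The
axiom of permutation symmetry enters only in the proof of locality.

Cyclic symmetry leaves a substitute for locality. It reflects the fact
that left and right multiplication of matrices commute.

\begin{Theorem}\label{Thm:Minkowski}
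For small $\eps>0$ there are a Hilbert space with a unitary
positive-energy representation of the Poincar\'e group and the
dilations, a unique vacuum, and two hermitian scalar tempered fields
$\phi,\phi'$ of dimension $\Delta$ on four-dimensional Minkowski space,
with the following properties. The Wightman functions of either field
are the analytic continuations of the $S_n$, and
\begin{align}
[\phi(x),\phi'(y)]=0\qquad\text{for $x-y$ spacelike.}
\label{local}
\end{align}
\end{Theorem}
\pf Consider words whose letters are points of $\R^4$, each labelled
$\phi$ or $\phi'$. For a word $W$ let $M(W)$ list its $\phi$-points in
the given order and then its $\phi'$-points in the opposite order.
Define the Schwinger function of $W$ as $S_n(M(W))$. Let $*$ denote
reversal combined with $\vartheta$. Then $M(W^*W')$ is a cyclic
permutation of $M(W)^*M(W')$. Hence reflection positivity and
clustering for words follow from Theorem~\ref{Thm:main}(iii),(iv),(vi).
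Together with (i) and (ii) this gives the fields. The dilations are
unitary because the $S_n$ are homogeneous.

The list $M(W)$ does not change if neighbouring letters $j,j+1$ with
different labels are exchanged. Let $\pi$ be this transposition, and
consider the configuration $x_k=(0,k,\pi(k),0)$. Euclidean
configurations close to it can be rotated so as to be time-ordered in
either of the two orders. Real Minkowskian configurations close to it
are Jost points for both orders \cite{SW}. So the two Wightman
functions are analytic in a complex neighbourhood and agree there.
Thus the matrix elements of the commutator at $(x_j,x_{j+1})$ vanish
when all arguments lie in small open sets. The Reeh-Schlieder argument
\cite{SW}, which needs only the spectrum condition, removes the
restriction on the other arguments. Finally, Poincar\'e transformations
and dilations act transitively on spacelike pairs. This gives
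(\ref{local}). \eop

\section{Interpretation}

We have obtained a four-dimensional theory without cut-offs which is
reflection positive, clustering and conformally invariant. Its
connected functions decay in every channel, in contrast to those of
\cite{GW13}, and none of them vanishes for $n\ge2$.

The interaction cannot be produced by taking Wick polynomials. In four
dimensions a dilation covariant scalar generalised free field of
positive metric has dimension at least $1$, by the K\"all\'en-Lehmann
representation. A Wick monomial of degree two or more in such fields
and their derivatives thus has dimension at least $2$. This holds on
the symmetric as well as on the full Fock space. A Wick polynomial of
dimension $\Delta<2$ is therefore linear, and its three-point function
is zero. By Theorem~\ref{Thm:main}(v), $\phi$ is not of this form.

The result has three limitations.
\begin{enumerate}
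\item The theory is not a Wightman theory in the strict sense. If
$x_3,x_4$ are moved away together, $S_4(x_1,x_2,x_3,x_4)$ tends to
$G(x_1,x_2)G(x_3,x_4)$, whereas $S_4(x_1,x_3,x_2,x_4)$ tends to zero.
So $S_4$ is not symmetric and $\phi$ is not local. This is a
consequence of planarity, and (\ref{local}) is the causality which
remains.
\item The propagator is long-range and the theory is scale invariant.
We make no statement about particles or an $S$-matrix, nor about the
Stieltjes property in the self-dual quartic model of \cite{GW13}.
\item The theory is defined directly by planar diagrams. We do not
claim that it is a limit of measures at finite $\theta$ or finite $N$,
where the cubic action is unbounded below.
\end{enumerate}
The last point is no obstacle to positivity.
Proposition~\ref{Prop:cut} uses neither the sign of the vertex nor a
lower bound on an action. In the planar limit, absolute convergence of
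the sum over diagrams takes the place of stability.

\begin{appendix}
\section{Uniform bounds on amplitudes}

The following lemma adapts the multiscale proof of the uniform Weinberg
theorem by Feldman, Magnen, Rivasseau and S\'en\'eor \cite{FMRS}. We
need to lose exactly one factor $1/\eps$ per triangle.

Identify $\R^4\cup\{\infty\}$ with the sphere of diameter one. With
$w(x)=(1+|x|^2)^{-1/2}$, its volume element is $w^8dx$ and its chordal
distance is $\chi(x,y)=w(x)w(y)|x-y|$, $\chi(x,\infty)=w(x)$. Let $H$
be a connected graph with $N$ edges and exponents $a_e\in[0,4]$. Some
of its points, at least one, are \emph{pinned} at distinct positions.
The others have degree at most four and are integrated over the sphere.
For a connected subgraph $U$ with $|U|$ points put
\[
\omega(U)=4(|U|-1)-\sum_{e\in U}a_e\;,
\]
and let $b(U)$ be the number of its points which meet an edge outside
$U$.

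\begin{Lemma}\label{Lem:Weinberg}
Assume for all connected subgraphs $U$ with at least one edge:
\begin{enumerate}\itemsep 0pt
\item[(W1)] $\omega(U)\ge b(U)-8$;
\item[(W2)] $\omega(U)\ge\frac14$ if $U$ has at most one pinned point,
except for $k$ disjoint subgraphs for which $\omega(U)\ge\eps$.
\end{enumerate}
Then $\int\prod_e\chi_e^{-a_e}\le CK^N\eps^{-k}$. The constant $C$
depends only on the number and the degrees of the pinned points and on
a lower bound $\rho$ for their distances.
\end{Lemma}
\pf Decompose the integral according to scales $j_e\in\mathbb N$ with
$2^{-j_e-1}<\chi_e\le2^{-j_e}$. For $j\ge1$ let $H_j$ consist of the
edges with $j_e\ge j$. Identify the pinned points, and choose a
spanning tree greedily in the order of decreasing scale. A component
$U$ of $H_j$ with $p(U)$ pinned points contains
$|U|-\max(1,p(U))$ tree edges. Integration from the leaves gives
$K2^{-4j_e}$ per tree edge. The contribution of $(j_e)$ is thus at most
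\[
K^N\prod_{j\ge1}\;\prod_{U\ \text{component of}\ H_j}
2^{-\omega(U)+4(p(U)-1)_+}\;.
\]
Put $c=\frac1{37}$. If $U$ is not exceptional and $p(U)\le1$, then (W1)
and (W2) give $\omega(U)\ge c(1+b(U))$. Components with $p(U)\ge2$
occur only for $2^j\le N/\rho$. By (W1) we may use the same bound for
them, at the total cost of a fixed power of $N/\rho$, which is at most
$C2^N$. It remains to sum over $(j_e)$ the product of $2^{-\eps}$ for
each exceptional component and $2^{-c(1+b(U))}$ for each other one.

An exceptional $U$ is a component of $H_j$ for $n_U\ge0$ consecutive
values of $j$. Lower the scales of all its edges by $n_U$. This removes
these occurrences and preserves all other components with their
multiplicities. The old scales are determined by the new ones and the
$n_U$. The sums over the $n_U$ give
$(1-2^{-\eps})^{-k}\le(K/\eps)^k$.

Now no exceptional component is left. Let $j_x^+$ and $j_x^-$ be the
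largest and smallest scale at a point $x$. For $j_x^-<j\le j_x^+$ the
point is counted in $b(U)$. The product is therefore at most
$2^{-c\max_ej_e}\prod_x2^{-c(j_x^+-j_x^-)}$. The first factor controls
the scale of one edge. We then run through the points along a spanning
tree of $H$. Given one scale at $x$, the sum over the other scales at
$x$ is at most $\sum_{r\ge0}(2r+1)^{\deg x}2^{-cr}$. \eop

\begin{Corollary}\label{Cor:bounds}
Let $D$ be a connected diagram with $v$ vertices and no bonds, let
$g>0$ be arbitrary, and use the kernels (\ref{kernels}).
\begin{enumerate}\itemsep 0pt
\item[(a)] If $D$ is primitive, then $A^{\rm amp}_D\le C(Kg)^v$.
\item[(b)] Let $D$ have two or three legs, $v\ge2$, and no $2$-part
other than the whole. Let $e$ be an inner line contained in every
correction; for three legs, $e$ may also be a side of a triangle. Then
the bound in (a) holds with an extra factor $|e|^s$, $s\in\{1,2\}$, in
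the integrand.
\item[(c)] If $D$ is a skeleton with $n\ge3$ legs, then
$\int A_D\prod_iw(x_i)^{2\tD}dx_i\le K^n(Kg)^v$.
\item[(d)] For such a skeleton, a compact set $X$ and $0<m<n$, the
integral of $A_D$ with $m$ given arguments in $X+a$ and the others in
$X$ is at most $C|a|^{-2}(Kg)^v$ for large $|a|$.
\end{enumerate}
In (a) and (b), $C$ depends only on the distinct external points. In
(d) it depends only on $n$ and $X$.
\end{Corollary}
\pf Let $H$ be the graph formed by the sides of the triangles, with
exponent $\tD$, and the inner lines, with exponent $2\Delta$. Count the
legs as half-edges of exponent $2\Delta$. The exponents at each point
add up to $8$. Hence we may replace Euclidean distances and volumes by
spherical ones, up to powers of $w$ at the external points. For the
same reason
\begin{align}
\omega(U)=\frac12\sum_{h\in\partial U}a_h-4\;,
\label{omega}
\end{align}
where $\partial U$ is the set of half-edges at points of $U$ which do
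not belong to $U$. Each $a_h$ is at least $\tD>\frac52$. This gives
$\omega(U)\ge|\partial U|-4$, and $\omega(U)\ge1$ for
$|\partial U|\ge4$.

Let $U$ have an edge and $|\partial U|\le3$. A triangle which $U$ meets
without containing it contributes at least two half-edges to
$\partial U$. So there is at most one such triangle, and $U$ contains
of it one corner, one side, or two sides. Delete the corner in the
first case, and complete the triangle in the other two. This lowers
$|\partial U|$ and produces a part with at most two legs. It follows
that $U$ is one of the following:
\begin{itemize}\itemsep 0pt
\item a triangle or a correction with three legs, with
$\omega(U)=3\Delta-4=\eps$;
\item for $D$ with two legs, all of $H$, or $H$ without one external
point; the latter has $\omega(U)=0$.
\end{itemize}
In all cases we apply Lemma~\ref{Lem:Weinberg} with the $v$ triangles
as exceptional subgraphs. The factor $\eps^{-v}$ combines with
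$(\eps g)^v$ from (\ref{kernels}).

(a) Pin the three external points. The only correction contains all of
them, so (W1) and (W2) hold.

(b) Pin the external points. If $e$ has ends $u,u'$, then
$|e|^s=\chi_e^s\,\chi(u,\infty)^{-s}\chi(u',\infty)^{-s}$. So we lower
$a_e$ by $s$ and join $u,u'$ to a pinned point $\infty$ by edges of
exponent $s$. All subgraphs in the list, apart from triangles, contain
$e$ and gain $s\ge1$. Next let $\infty$ be the only pinned point of
$U$. A component $U_1$ of $U\setminus\{\infty\}$ which is attached by
one new edge contributes $\omega(U_1)+4-s\ge2$ to $\omega(U)$. If it is
attached by both, then $\omega(U_1)\ge\omega(U_1\cup e)\ge s$, and it
contributes $\omega(U_1)+4-2s\ge2$. This proves (W2). The new edges
raise $b(U)$ by at most three, and (W1) follows from (\ref{omega}).

(c) Add the legs and their outer ends to $H$, and pin one outer end.
The bound will not depend on its position, over which we integrate
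last. For a subgraph with $m(U)$ outer ends, (\ref{omega}) becomes
\begin{align}
\omega(U)=\frac12\sum_{h\in\partial U}a_h-4+m(U)\tD\;.
\label{omega2}
\end{align}
This gives (W1). A subgraph of the old graph has $\omega\ge0$, and each
added leg raises $\omega$ by $\alpha>1$. This gives (W2).

(d) The points of $X+a$ have chordal distance at most $C|a|^{-2}$ from
$a$. For the $m$ points in $X+a$ we therefore have
\[
\prod_iw(x_i)^{-2\tD}\le C|a|^{-2}\prod_i\chi(x_i,a)^{-\tD-1/m}\;.
\]
Use the graph of (c), with an outer end in $X$ pinned. Join the $m$
points to a further pinned point $a$ by edges of exponent
$\tD+\frac1m$. Let $U$ contain $a$ and $m'$ of the new edges. Applying
(\ref{omega2}) to the components of $U\setminus\{a\}$ gives
\[
\omega(U)\ge\frac12\sum_{h\in\partial(U\setminus\{a\})}a_h
+(m(U)-m')\tD-1\;,
\]
where $\partial$ refers to the graph of (c). This implies (W1). If $U$
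misses the other pinned point, the sum is not empty, and
$\omega(U)\ge\frac12\tD-1\ge\frac14$. Subgraphs without $a$ satisfy
(W1) and (W2) as in (c). \eop

\end{appendix}

\end{document}
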